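# On a conjecture of Granville and Pomerance concerning Carmichael numbers with $k$ prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C_k(x)$ count the Carmichael numbers up to $x$ having exactly $k$ prime factors. We prove that $C_k(x)\ge x^{1/k-o(1)}$ for each sufficiently large fixed $k$, which is the lower bound conjectured by Granville and Pomerance. In particular, there are infinitely many Carmichael numbers with a bounded number of prime factors. This was previously known only under unproved hypotheses on prime tuples.

2020 Mathematics Subject Classification: Primary 11N25, 11A51; Secondary 11N36.

## 1. Introduction

A composite number $n$ is a Carmichael number if $b^n\equiv b \pmod n$ for all integers $b$. By Korselt's criterion, this means that $n$ is squarefree and $p-1\mid n-1$ for every prime $p\mid n$. Write $C_k(x)$ for the number of Carmichael numbers $n\le x$ with exactly $k$ prime factors. The first conjecture below is an old problem, and the second is its quantitative form from [GP].

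**Conjecture 1.** *For each $k\ge3$, there are infinitely many Carmichael numbers with exactly $k$ prime factors.*

**Conjecture 2 (Granville–Pomerance).** *For each $k\ge 3$, $C_k(x)=x^{1/k+o(1)}$ as $x\to\infty$.*

Chernick [C] found products of linear forms, such as $(6m+1)(12m+1)(18m+1)$, which are Carmichael numbers whenever all the factors are prime. Conjecture 1 is therefore a consequence of the following.

**Dickson's Conjecture.** *Finitely many integral linear polynomials with positive leading coefficients, whose product has no fixed prime divisor, are simultaneously prime infinitely often.*

Alford, Granville and Pomerance [AGP] proved that there are infinitely many Carmichael numbers, but their construction does not bound the number of prime factors. Wright [Wr] obtained such a bound from a weakened, still unproved, form of Dickson's Conjecture (see also the introduction of [L]). Unconditionally, Larsen and Wright [LW] showed that for each large $k$ there is at least one Carmichael number with $k$ prime factors. Conjecture 1 has not been known for any value of $k$. We prove it, together with the lower bound in Conjecture 2, for all but finitely many $k$.

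**Theorem 1.** *There is an absolute constant $k_0$ such that, for every $k\ge k_0$, infinitely many Carmichael numbers have exactly $k$ prime factors.*

**Theorem 2.** *Let $a=\pm1$, $k\ge k_0$ and $x\ge x_0(k)$. At least $x^{1/k}\exp(-(\log x)^{1/4})$ integers $n\le x$ are products of $k$ distinct primes and satisfy $p-a\mid n-a^k$ for every prime $p\mid n$.*

**Corollary 3.** *For each $k\ge k_0$ we have $C_k(x)\ge x^{1/k-o(1)}$. For odd $k\ge k_0$ the same bound holds for Lucas–Carmichael numbers, which are defined by $p+1\mid n+1$ in place of $p-1\mid n-1$.*

We have not computed $k_0$. The proof gives nothing for small $k$, and it does not address the upper bound in Conjecture 2.

As in [E] and [AGP], we multiply primes $p$ for which $p-1$ divides a common modulus. Our primes have the form $gbM(w)+1$, where $g$ and $w$ are common to all of them, $b$ is small, and $M$ runs through a fixed finite set of polynomials. The multiplier $g$ is nilpotent of bounded order modulo the relevant modulus. On taking logarithms, Korselt's criterion then follows from a fixed system of linear equations in the power sums of the $b$'s.

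For a given $g$, we can guarantee many primes in only a fixed proportion of our families. The polynomials are therefore chosen so that any such proportion suffices to solve the system. The primes are found by averaging over $g$ and controlling moments with an upper bound sieve. Ford and Konyagin [FK] used this technique to remove a prime tuples hypothesis from a problem on the values of $\sigma$ and $\phi$.

## 2. Preliminary lemmas

The letter $p$ denotes a prime, and $\|\cdot\|$ is the distance to the nearest integer. A finite family of vectors *positively spans* a real vector space if every nonzero linear functional is negative on one of them. Equivalently, the origin is interior to their convex hull.

Given $K\ge 1$ and polynomials $T,M\in\mathbb Z[z]$, put
$$
\Lambda_M(\xi_1,\dots,\xi_K)=\sum_{j=1}^K\frac{(-1)^{j-1}}{j}\,\xi_jT^{j-1}M^j,\qquad \gamma_M(\mu)=\Lambda_M(\mu,\mu^2,\dots,\mu^K).
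$$
Lemma 1 reduces the required divisibility to a linear relation among such polynomials. Lemmas 2 and 3 show that real relations with positive coefficients are plentiful.

**Lemma 1.** *Let $T\in\mathbb Z[z]$ be monic and squarefree, and let $F\in\mathbb Z[z]$ be a monic divisor of $T$. Let $a=\pm1$, let $Z$ be a power of $2$, and let $D,w,g$ be positive integers with*
$$
2\mid D,\qquad (T(w),D)=1,\qquad D\mid g,\qquad aZg\equiv T(w)\pmod{T(w)^K}.
$$
*Suppose that $b_\nu\in\mathbb N$ and $M_\nu\in\mathbb Z[z]$ $(1\le\nu\le k)$ satisfy*

(i) *the numbers $p_\nu=gb_\nu M_\nu(w)+a$ are distinct primes,*

(ii) *each $b_\nu M_\nu(w)$ divides $DF(w)^K$,*

(iii) *$D$ divides $\sum_\nu b_\nu M_\nu(w)$,*

(iv) *$F^K$ divides $\sum_\nu\gamma_{M_\nu}(b_\nu/Z)$ in $\mathbb Q[z]$.*

*Then $n=p_1\cdots p_k$ satisfies $p_\nu-a\mid n-a^k$ for every $\nu$.*

*Proof.* In $\mathbb Q[z]/(F^{K+1})$ we have $T^{K+1}=0$, so $T\gamma_M(\mu)=\log(1+\mu TM)$. Multiplying (iv) by $T$ and exponentiating gives
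$$
\Pi:=\prod_\nu(1+b_\nu TM_\nu/Z)\equiv1\pmod{F^{K+1}}.
$$
Let $S_j$ be the $j$th elementary symmetric function of the polynomials $b_\nu M_\nu$. As $T$ is squarefree, $F^K$ divides
$$
Z(\Pi-1)/T=\sum_{j=1}^k(T/Z)^{j-1}S_j.
$$
The quotient has coefficients in $\mathbb Z[1/2]$, because $F$ is monic. Since $F(w)$ is odd, the congruence for $g$ shows that $F(w)^K$ divides
$$
\sum_{j=1}^k(ag)^{j-1}S_j(w)=\frac{a^kn-1}{ag}.
$$
By (iii) and $D\mid g$, so does $D$. Hence $gDF(w)^K\mid n-a^k$, and (ii) completes the proof. ∎

**Lemma 2.** *Let $0<\delta<1$. There are integers $r,E\ge2$ and distinct monic quadratics $Q_{u,l}\in\mathbb Z[z]$ $(1\le u\le r,\ 1\le l\le3)$, with roots in $\mathbb Z[i]\setminus\mathbb Z$, having the following properties. Put*
$$
K=E+1,\qquad F_u=Q_{u,1}Q_{u,2}Q_{u,3},\qquad T=F_1\cdots F_r,
$$
$$
\mathcal M_u=\{Q_{u,1}^{e_1}Q_{u,2}^{e_2}Q_{u,3}^{e_3}:1\le e_1,e_2,e_3\le E\},\qquad \mathcal M=\mathcal M_1\cup\dots\cup\mathcal M_r.
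$$
*Then $T$ has no fixed prime divisor. Moreover, if $\mathcal A\subset\mathcal M$ and $|\mathcal A|\ge\delta|\mathcal M|$, there are $u\ne v$ such that, for each $1\le j\le K$, the polynomials $M^j$ with $M\in\mathcal A\cap(\mathcal M_u\cup\mathcal M_v)$ positively span $\mathbb R[z]/(F_uF_v)$.*

*Proof.* Take $r=\lceil300/\delta^2\rceil$ and $E$ large. Implied constants may depend on $\delta$ but not on $E$. By a root we mean a root in the upper half-plane. Write $\alpha(Q,\zeta)=\frac1{2\pi}\arg Q(\zeta)\in\mathbb R/\mathbb Z$. We first choose the quadratics so that, for each $u$ and any two distinct roots $\zeta,\zeta'$ of $T/F_u$,
$$
\bigl|\log|Q_{u,1}(\zeta)|-\log|Q_{u,1}(\zeta')|\bigr|\gg1,\tag{1}
$$
$$
\max_{l\le3}\|m\alpha(Q_{u,l},\zeta)+m'\alpha(Q_{u,l},\zeta')\|>E^{-3/4}\qquad(m,m'\in\mathbb Z,\ 1\le|m|,|m'|\le2K).\tag{2}
$$

Identify monic real quadratics with points of the plane through their coefficients. Start from the points $(z-2^n)^2+1$, $1\le n\le3r$. They lie on a parabola, so no three are collinear. The value of the $n$th at the root of the $n'$th has modulus $\Delta\sqrt{\Delta^2+4}$, where $\Delta=|2^n-2^{n'}|$. For fixed $n$ these $\Delta$ are distinct. Hence (1) holds when each $Q_{u,l}$ lies in a sufficiently small open disc about its own starting point.

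The map $Q\mapsto Q(\zeta)$ is an affine bijection from the plane to $\mathbb C$, vanishing at the quadratic $Q_\zeta$ with root $\zeta$. The level curves of $\alpha(\cdot,\zeta)$ are thus rays from $Q_\zeta$. It follows that
$$
Q\mapsto(\alpha(Q,\zeta),\alpha(Q,\zeta'))
$$
has nonzero Jacobian unless $Q,Q_\zeta,Q_{\zeta'}$ are collinear. Fix the discs so small that, whenever these three points lie in different discs, this map is injective on the disc of $Q$ and has Jacobian $\gg 1$ in absolute value.

Choose the $Q_{u,l}$ independently and uniformly from their discs. Given $\zeta,\zeta'$, the three pairs of angles in (2) are independent and have bounded densities. So each instance of (2) fails with probability $O(E^{-9/4})$. There are $O(E^2)$ instances, and therefore some choice satisfies all of them.

As (2) is an open condition, we may move the roots into $\mathbb Q(i)$. Next multiply all roots by one positive integer, so that they become Gaussian integers divisible by $(6r)!$. This preserves (1) and (2). Now $T\equiv z^{6r}\pmod p$ for $p\le6r$, while $T$ has fewer than $p$ zeros modulo any larger $p$. Thus $T$ has no fixed prime divisor.

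Let $\mathcal A$ be given, and identify $\mathcal A_u=\mathcal A\cap\mathcal M_u$ with a set of exponent vectors $\mathbf e\in[1,E]^3$. At least $\delta r/2\ge150/\delta$ indices $u$ have $|\mathcal A_u|\ge\delta E^3/2$. Fix one of them. Call $v\ne u$ *bad for $u$* if, for some $1\le j\le K$, the $M^j$ with $M\in\mathcal A_u$ fail to positively span $\mathbb R[z]/(F_v)\cong\mathbb C^3$. We claim that at most $73/\delta$ indices are bad for $u$.

If $v$ is bad, there are complex numbers $c_\zeta$, not all zero and indexed by the three roots of $F_v$, such that
$$
\operatorname{Re}\sum_\zeta c_\zeta M(\zeta)^j\ge0\qquad(M\in\mathcal A_u).\tag{3}
$$
For $c_\zeta\ne0$, let $\Omega_\zeta$ be the set of all exponent vectors for which $|c_\zeta M(\zeta)^j|$ is at least $20$ times the modulus of each other term. The logarithm of the modulus of a nonzero term is an affine function of $\mathbf e$. Hence the $\Omega_\zeta$ are the sets of lattice points in disjoint convex regions. By (1), they cover all but $O(1)$ values of $e_1$ for each $(e_2,e_3)$.

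On $\Omega_\zeta$ put $\theta=\arg(c_\zeta M(\zeta)^j)$ and
$$
f_v(\mathbf e)=\cos\theta-\tfrac12\cos2\theta=\tfrac12+\cos\theta-\cos^2\theta,
$$
and put $f_v=0$ elsewhere. Then $|f_v|\le3/2$. On $\mathcal A_u\cap\Omega_\zeta$, (3) gives $\cos\theta\ge-1/10$, so that $f_v>1/3$. For large $E$ it follows that
$$
\sum_{\mathbf e\in\mathcal A_u}f_v(\mathbf e)\ge|\mathcal A_u|/4.
$$

Let $v,v'$ be distinct bad indices. On each intersection $\Omega_\zeta\cap\Omega_{\zeta'}$ of their regions, $f_vf_{v'}$ is a bounded combination of exponentials in $\mathbf e$ whose frequencies are those in (2). Summing geometric progressions in the direction $l$ supplied by (2), we obtain $\sum_{\mathbf e}f_vf_{v'}\ll E^{11/4}$. If there are $N$ bad indices, the Cauchy–Schwarz inequality now gives
$$
\frac{N^2|\mathcal A_u|}{16}\le\sum_{\mathbf e}\Bigl(\sum_vf_v(\mathbf e)\Bigr)^2\le\frac94NE^3+O(E^{11/4}).
$$
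This proves the claim.

Since $150/\delta>2\cdot73/\delta+1$, two of our indices $u,v$ are such that neither is bad for the other. Finally,
$$
\mathbb R[z]/(F_uF_v)=\mathbb R[z]/(F_u)\oplus\mathbb R[z]/(F_v).
$$
The $j$th powers of the members of $\mathcal A_u$ vanish in the first summand and positively span the second. For $\mathcal A_v$ the roles are reversed. ∎

**Lemma 3.** *Let $0<\delta<1$, and take the polynomials given by Lemma 2 for $\delta/2$. There is a finite nonempty set $\mathcal U\subset[1,\infty)$ such that every subset of $\mathcal M\times\mathcal U$ of density at least $\delta$ contains a set $\mathcal F$ of the following kind. For some $u\ne v$ we have $\mathcal F\subset(\mathcal M_u\cup\mathcal M_v)\times\mathcal U$, and the $\gamma_M(\mu)$ with $(M,\mu)\in\mathcal F$ positively span*
$$
V=\mathbb R[z]/(F^K),\qquad F=F_uF_v.
$$

We call such an $\mathcal F$ a *spanning set*.

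*Proof.* Let $\mathcal U=\{B^3,B^6,\dots,B^{3H}\}$, where $H=\lceil2^{|\mathcal M|+1}K^2/\delta\rceil$ and $B$ is large. For at least $\delta H/2$ values of $\mu$, the fibre of the given subset over $\mu$ has density at least $\delta/2$ in $\mathcal M$. So there is a set $\mathcal U'$ of $K^2$ such values with the same fibre $\mathcal A$. Take $u,v$ from Lemma 2, and put
$$
\mathcal A'=\mathcal A\cap(\mathcal M_u\cup\mathcal M_v),\qquad\mathcal F=\mathcal A'\times\mathcal U'.
$$

Suppose that a nonzero functional $\psi$ on $V$ is nonnegative at all $\gamma_M(\mu)$ with $(M,\mu)\in\mathcal F$. Fix a norm on $V$, and let $\eta_j$ be the norm of the functional $f\mapsto\psi(T^{j-1}f)$. Thus $\eta_1>0$ and $\eta_{K+1}=0$.

The ratio of two given nonzero terms $\eta_j\mu^j$, $\eta_{j'}\mu^{j'}$ lies in $[1/B,B]$ for at most one $\mu\in\mathcal U$. Hence there are $\mu\in\mathcal U'$ and $j\le K$ with
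$$
\eta_{j'}\mu^{j'}\le\eta_j\mu^j/B\qquad(j'\ne j).
$$
The functional $\psi^*(f)=(-1)^{j-1}\psi(T^{j-1}f)/\eta_j$ has norm $1$, while $f\mapsto\psi^*(Tf)$ has norm $\eta_{j+1}/\eta_j\le1/B$. Also, for $M\in\mathcal A'$,
$$
0\le\psi(\gamma_M(\mu))=\eta_j\mu^j\bigl(\psi^*(M^j)/j+O(1/B)\bigr).
$$

If this occurs for arbitrarily large $B$, pass to a sequence along which $\mathcal A,u,v,j$ are constant and $\psi^*$ converges. The limit is nonzero, vanishes on $TV=FV$, and is nonnegative at $M^j$ for all $M\in\mathcal A'$. This contradicts Lemma 2. So every sufficiently large $B$ is suitable. ∎

The next lemma will convert real relations into exact ones. Put $\kappa=K(K+1)/2$ and $s=K^2+K+2$. For a finite set $\mathcal S$ of integers, let
$$
\mathbf P(\mathcal S)=\sum_{b\in\mathcal S}(b,b^2,\dots,b^K),
$$
and let $J(\mathcal S)$ be the number of solutions in $\mathcal S$ of
$$
b_1^j+\dots+b_s^j=b_{s+1}^j+\dots+b_{2s}^j\qquad(1\le j\le K).\tag{4}
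$$
The argument is of Schnirelmann's type, and its last step is a weak form of Sárközy's finite addition theorem [S].

**Lemma 4.** *Given $K$ and $C\ge1$, there are positive integers $q,h$ with the following property. Let $R\ge1$, and let the integer $Z$ be large in terms of $K,C,R$. Suppose that*
$$
\mathcal S\subset[1,CZ],\qquad|\mathcal S|\ge Z^{1/2},\qquad J(\mathcal S)\le C|\mathcal S|^{2s}Z^{-\kappa}.\tag{5}
$$
*Then there is $\mathbf x\in\mathbb Z^K$ such that, whenever $1\le n\le R$ and $\mathbf v\in\mathbb Z^K$ satisfy*
$$
\mathbf v\equiv n\mathbf x\pmod q,\qquad|v_j-nx_j|\le nZ^j\quad(1\le j\le K),
$$
*we have $\mathbf v=\mathbf P(\mathcal S')$ for some $\mathcal S'\subset\mathcal S$ with exactly $nh$ elements. The set $\mathcal S'$ may be chosen to avoid any $R$ prescribed integers.*

*Proof.* Implied constants depend on $K$ and $C$ only, unless indicated. Let $N(\mathbf v)$ be the number of ordered $(2s+2)$-tuples from $\mathcal S$ whose vector of power sums is $\mathbf v$. By orthogonality and the triangle inequality, at most $J(\mathcal S)$ of them have prescribed entries in two given places. In particular,
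$$
N(\mathbf v)\le C|\mathcal S|^{2s+2}Z^{-\kappa}.
$$
The function $N$ is supported in a box with sides $O(Z^j)$, and its sum is $|\mathcal S|^{2s+2}$. Hence there is a set $\Sigma$ of $\gg Z^\kappa$ vectors on which $N(\mathbf v)\gg|\mathcal S|^{2s+2}Z^{-\kappa}$.

Only $O_R(|\mathcal S|^{2s+1}Z^{-\kappa})$ of the tuples counted by $N(\mathbf v)$ have a repeated entry or meet a given set of size $O_R(1)$. So any sum of $O_R(1)$ members of $\Sigma$ can be represented, one summand at a time, by distinct elements of $\mathcal S$ avoiding the prescribed integers.

By the pigeonhole principle, there is $\mathbf x_0$ for which $\Sigma'=\Sigma\cap(\mathbf x_0-\Sigma)$ has $\gg Z^\kappa$ elements. Then
$$
\mathbf x_0+(\Sigma'-\Sigma')\subset\Sigma+\Sigma.
$$
For each $j$, some line parallel to the $j$th axis contains $\gg Z^j$ points of $\Sigma'$. So $\Sigma'-\Sigma'$ meets that axis in a symmetric set $U\ni0$ of $\gg Z^j$ integers, whose largest element $m$ satisfies $m\asymp Z^j$.

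The image of $U$ in $\mathbb Z/m\mathbb Z$ has density at least some $\eta\gg1$. It therefore generates a subgroup of index at most $1/\eta$. Every element of this subgroup is a sum of at most $3/\eta$ elements of the image. Indeed, the translates of the image by every third partial sum of a shortest representation are disjoint.

Take $\eta$ independent of $j$, and put $q=\lfloor1/\eta\rfloor!$. After adding $O(1)$ copies of $\pm m$, we see that every multiple of $q$ in $[-qZ^j,qZ^j]$ is a sum of $O(1)$ elements of $U$. Padding with zeros, we find $h_0=h_0(K,C)$ such that every vector $q\mathbf m$ with $\mathbf m\in\mathbb Z^K$, $|m_j|\le Z^j$, is a sum of exactly $h_0$ elements of $\Sigma'-\Sigma'$.

Put $\mathbf x=h_0\mathbf x_0$. Each $\mathbf v$ in the statement is then a sum of exactly $2nh_0$ members of $\Sigma$. The lemma follows with $h=2h_0(2s+2)$. ∎

The remaining three lemmas contain the analytic input.

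**Lemma 5.** *Let $f$ be a product of $h$ integral linear polynomials, with $\rho(p)$ zeros modulo $p$, and let $2\le Y\le N$. Among any $N$ consecutive integers $n$, the number for which $f(n)$ has no prime factor $\le Y$ is at most*
$$
A_hN\prod_{p\le Y}\Bigl(1-\frac{\rho(p)}p\Bigr),
$$
*where $A_h\ge1$ depends only on $h$.*

*Proof.* If $\rho(p)=p$ for some $p\le Y$, the count is zero. Otherwise $\rho(p)\le\min(h,p-1)$ for $p\le Y$, and [HR, Theorem 2.2] applies. ∎

**Lemma 6.** *Fix $K\ge3$ and $0<\eta<1$. Consider the solutions of (4) in integers of $[1,N]$ having no prime factor $\le N^\eta$. The number with a repeated entry is $O(N^{2s-1-\kappa})$, and the number with distinct entries is $O(N^{2s-\kappa}(\log N)^{-2s})$.*

*Proof.* Since $s-1=K^2+K+1$, Vinogradov's mean value theorem in the form [Wo, Theorem 1.2] gives
$$
\int_{[0,1]^K}\Bigl|\sum_{n\le N}e^{2\pi i(\alpha_1n+\dots+\alpha_Kn^K)}\Bigr|^{2s-2}d\boldsymbol\alpha\ll N^{2s-2-\kappa}.
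$$
The system (4) is translation invariant. By orthogonality, it therefore has $O(N^{2s-2-\kappa})$ solutions in $[-N,N]$ with two entries prescribed. This gives the first bound.

Group the solutions with distinct entries into classes under translation, and put $\Delta=\prod_{\nu<\nu'}|b_\nu-b_{\nu'}|$. By Lemma 5, the number of solutions counted in one class is
$$
\ll\frac{N}{(\log N)^{2s}}\Bigl(\frac{\Delta}{\phi(\Delta)}\Bigr)^{2s}
\le\frac{N}{(\log N)^{2s}}\sum_{\nu<\nu'}\Bigl(\frac{|b_\nu-b_{\nu'}|}{\phi(|b_\nu-b_{\nu'}|)}\Bigr)^{4s^3}.
$$
Translating so that $b_{\nu'}=0$, we see that $O(N^{2s-2-\kappa})$ classes have a given value of $b_\nu-b_{\nu'}$. The second bound now follows from $\sum_{m\le N}(m/\phi(m))^\beta\ll_\beta N$, which holds for every $\beta>0$ [FK, Lemma 5]. ∎

**Lemma 7.** *For large $y$ there is a prime $\ell$, tending to infinity with $y$, with the following property. Uniformly for $x\ge\exp(y^5)$ and $m\le\exp(y^2)$ with $\ell\nmid m$, each reduced class modulo $m$ contains $(1+o(1))x/(\phi(m)\log x)$ primes of $(x,2x]$.*

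*Proof.* By Page's theorem [D, §14], at most one real primitive character of conductor $\le\exp(y^2)$ has an $L$-function with a real zero exceeding $1-c_1/y^2$. Here $c_1>0$ is absolute. If this character exists, let $\ell$ be the largest prime factor of its conductor. The conductor tends to infinity with $y$ and is squarefree apart from a factor dividing $8$, so $\ell\to\infty$. Otherwise let $\ell$ be any prime exceeding $y$.

For $(b,m)=1$, the prime number theorem for progressions [D, §20] now gives
$$
\psi(x;m,b)=\frac{x}{\phi(m)}\bigl(1+O(x^{-c_1/y^2})\bigr)+O\bigl(xe^{-c_2\sqrt{\log x}}\bigr)
$$
with $c_2>0$ absolute. Both errors, and the contribution of proper prime powers, are $o(x/\phi(m))$. ∎

## 3. The main argument

Let $a=\pm1$, and put $\delta=1/(40A_2)$. Fix $r,K,T,\mathcal M,\mathcal U$ as in Lemma 3. All of these are absolute. We call the elements $c=(M,\mu)$ of $\mathcal C=\mathcal M\times\mathcal U$ *cells*.

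Fix $0<\varepsilon<1$ so small that the following holds for every spanning set $\mathcal F$. If, for each $c=(M,\mu)\in\mathcal F$, the vector $\omega_c\in V$ is an average of vectors $\gamma_M(\mu')$ with $\mu\le\mu'\le\mu+\varepsilon$, then
$$
\sum_{c\in\mathcal F}\theta_c\omega_c=0\quad\text{for some real numbers }1\le\theta_c\ll1.\tag{6}
$$
This is possible because, for small $\varepsilon$, the convex hull of the $\omega_c$ contains a fixed ball about the origin. Hence $-\sum_c\omega_c$ is a combination of the $\omega_c$ with bounded nonnegative coefficients.

For the moment let $D$ be any even positive integer, and let the integer $X$ be large in terms of $D$. Put $y=(\log X)^{1/5}$, let $Z$ be the power of $2$ in $[y^{11s},2y^{11s})$, and take $\ell$ from Lemma 7. The sets
$$
\mathcal P_u=\{y^{1/4}<p\le y:\ p\ne\ell,\ p\equiv4u+1\pmod{2^{r+2}}\}\qquad(1\le u\le r)
$$
are disjoint. Their members are $1$ modulo $4$, so $Q_{u,1}$ has a zero modulo each $p\in\mathcal P_u$. There is therefore a positive integer $w\le e^{O(y)}$ with
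$$
p\mid Q_{u,1}(w)\quad(p\in\mathcal P_u,\ 1\le u\le r),\qquad(T(w),D\ell)=1.
$$
Indeed, as $T$ has no fixed prime divisor, the Chinese remainder theorem gives a progression of modulus $e^{O(y)}$, prime to $\ell$, on which all conditions except $\ell\nmid T(w)$ hold. One of its first $6r+1$ positive terms meets that condition too.

Put
$$
W_0=D\prod_{p\le y,\ p\nmid\ell T(w)}p,\qquad W=W_0T(w)^K\le e^{O(y)},
$$
and let $\mathcal G$ be the set of integers $g\in(WX,2WX]$ with
$$
W_0\mid g,\qquad aZg\equiv T(w)\pmod{T(w)^K}.
$$
Thus $\mathcal G$ consists of $X$ consecutive members of a class modulo $W$, each divisible by every prime factor of $W$. Probabilities and expectations refer to a uniformly chosen $g\in\mathcal G$.

Let $d\mid D$, and let $c=(M,\mu)$ be a cell with $M\in\mathcal M_u$. Define $\mathcal B(c,d)$ to be the set of $b\in[\mu Z,(\mu+\varepsilon)Z]$ that are $d$ times a product of distinct primes from $\mathcal P_u$. Since $M\mid F_u^{K-1}$, the choice of $w$ gives
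$$
bM(w)\mid DF_u(w)^K\qquad(b\in\mathcal B(c,d)).\tag{7}
$$
Finally, put
$$
\mathcal S(c,d;g)=\{b\in\mathcal B(c,d):gbM(w)+a\text{ is prime}\}.
$$

**Lemma 8.** *For each $d$ there is a constant $C(d)$, independent of $D$, with the following property. If $d\mid D$ and $X$ is large in terms of $D$, then for each cell $c$ the set $\mathcal S(c,d;g)$ satisfies (5), with $C=C(d)$, with probability at least $4\delta$.*

*Proof.* Write $\mathcal B$ and $\mathcal S$ for the two sets. Implied constants may depend on $d$, but $D$ affects only how large $X$ must be. First,
$$
|\mathcal B|\gg Z/\log Z.\tag{8}
$$
To see this, let $m$ run over products of $22s-1$ distinct primes of $\mathcal P_u\cap(y^{1/2-1/(110s)},y^{1/2}]$. Then $\sum1/m\gg1$ and $y^{1/2}\ll Z/m\ll y^{7/10}$. For each $m$ there are $\gg Z/(m\log Z)$ primes $p$ with $dmp\in\mathcal B$. Each element of $\mathcal B$ arises $O(1)$ times, which proves (8).

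Put $\varrho=W/(\phi(W)\log X)$, so that $\varrho\ge y^{-5}$. Let $b\in\mathcal B$ and $m=bM(w)$. By (7), every prime factor of $m$ divides $W$. The numbers $gm+a$ therefore run through a reduced class modulo $Wm$, and $\phi(Wm)=m\phi(W)$. Also $\ell\nmid Wm$ and $Wm\le e^{O(y)}$. Lemma 7 gives
$$
\Pr(b\in\mathcal S)=(1+o(1))\varrho.\tag{9}
$$

Next let $b_1,\dots,b_h\in\mathcal B$ be distinct, with $h\le2s$, and let $\Delta$ be the product of their differences. Write $g=g_0+Wn$ and apply Lemma 5, with $Y=N=X$, to the forms $gb_\nu M(w)+a$. Their values exceed $X$. For $p\nmid W\Delta$ we have $\rho(p)=h$, and so $1-\rho(p)/p\le(1-1/p)^h$.

A prime dividing $\Delta$ but not $W$ either equals $\ell$ or exceeds $y$. There are $O(1)$ such primes, since $|\Delta|\le y^{O(1)}$. By Mertens's theorem, for large $X$,
$$
\prod_{p\le X,\ p\nmid W\Delta}\Bigl(1-\frac1p\Bigr)\le(1+o(1))\frac W{\phi(W)}\prod_{p\le X}\Bigl(1-\frac1p\Bigr)\le\varrho.
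$$
Hence
$$
\Pr(b_1,\dots,b_h\in\mathcal S)\le A_h\varrho^h.\tag{10}
$$

By (8), $\varrho|\mathcal B|\ge2Z^{1/2}$ for large $X$. From (9) and (10),
$$
\mathbb E|\mathcal S|=(1+o(1))\varrho|\mathcal B|,\qquad\mathbb E|\mathcal S|^2\le(A_2+o(1))(\varrho|\mathcal B|)^2.
$$
By the Cauchy–Schwarz inequality, $|\mathcal S|\ge\frac12\varrho|\mathcal B|$ with probability at least $1/(5A_2)=8\delta$.

Now apply Lemma 6 to the numbers $b/d$, with $N=(\mu+1)Z$ and $\eta=1/(45s)$. Together with (10), it gives
$$
\mathbb E\,J(\mathcal S)\ll\varrho^{2s}\frac{Z^{2s-\kappa}}{(\log Z)^{2s}}+Z^{2s-1-\kappa}\ll(\varrho|\mathcal B|)^{2s}Z^{-\kappa}.
$$
In the last step we used (8) and $\varrho^{2s}\ge y^{-10s}\ge Z^{-10/11}$. By Markov's inequality, $J(\mathcal S)\ll(\varrho|\mathcal B|)^{2s}Z^{-\kappa}$ outside an event of probability at most $4\delta$. The lemma follows. ∎

We can now specify $D$. Fix an integer $L>|\mathcal C|/\delta$, and put $d_1=2$. Given $d_t$, let $q_t,h_t$ be the integers supplied by Lemma 4 for $C=C(d_t)$, and put $d_{t+1}=q_td_t$. Take $D=d_{L+1}$. All these numbers are absolute constants. Using several values $d_t$ will allow us to prescribe the number of prime factors exactly.

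**Lemma 9.** *There is an absolute constant $k_0\ge3$ with the following property. If $k\ge k_0$ and $X$ is large in terms of $k$, then for at least $2\delta X$ values $g\in\mathcal G$ there are a divisor $F$ of $T$ and $k$ pairs $(b_\nu,M_\nu)$, with $b_\nu\ll Z$ and $M_\nu\in\mathcal M$, satisfying (i)–(iv) of Lemma 1.*

*Proof.* For $1\le t\le L$, say that a cell $c$ is *active at level $t$* if $\mathcal S(c,d_t;g)$ satisfies (5) with $C=C(d_t)$. By Lemma 8, the expected proportion of active pairs $(c,t)$ is at least $4\delta$. So for at least $2\delta X$ values of $g$ the proportion is at least $2\delta$. Fix such a $g$.

At least $\delta L>|\mathcal C|$ levels have $\delta|\mathcal C|$ or more active cells. By Lemma 3, each of these levels has a spanning set of active cells, and two of these sets must intersect. We obtain levels $t<t'$, a spanning set $\mathcal F$ active at level $t$, and a cell $c^*\in\mathcal F$ which is also active at level $t'$.

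Let $F$ and $V$ be associated with $\mathcal F$, and write $q=q_t$, $h=h_t$. Note that $q$ divides $D$ and every element of $\mathcal S(c^*,d_{t'};g)$.

For $c\in\mathcal F$, let $M_c$ be its polynomial, and let $\mathbf x_c$ be the vector given by Lemma 4 for $\mathcal S(c,d_t;g)$, with $R=k$. Put $\hat{\mathbf x}_c=(x_{c,j}Z^{-j})_{j\le K}$. The case $n=1$ of that lemma shows that $\mathbf x_c$ is the vector of power sums of $h$ elements of $\mathcal B(c,d_t)$. Hence $\hat{\mathbf x}_c=O(1)$, and (6) applies to $\omega_c=\Lambda_{M_c}(\hat{\mathbf x}_c)/h$. Thus $(\theta_c\hat{\mathbf x}_c)_c$ lies in the subspace
$$
\mathcal K=\Bigl\{(\boldsymbol\xi_c)_c\in(\mathbb R^K)^{\mathcal F}:\ \sum_{c\in\mathcal F}\Lambda_{M_c}(\boldsymbol\xi_c)=0\text{ in }V\Bigr\}.
$$

This subspace is defined over $\mathbb Q$ and belongs to a fixed finite list. So each of its points is within $O(1)$ of an integer point of $\mathcal K$. For $\lambda\ge1$ put $n_c=\lceil\lambda\theta_c\rceil$. There is then an integer point $(\boldsymbol\xi_c)_c\in\mathcal K$ with
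$$
|\xi_{c,j}-n_c\hat x_{c,j}|\le C_1,\tag{11}
$$
where $C_1$ is absolute and, in particular, independent of $\lambda$. We may assume that $C_1\ge(1+\max\mathcal U)^K$. Take $\lambda=2C_1$.

The integer $k_1=hD\sum_cn_c$ is bounded by an absolute integer $C_2\ge 2$. Put $k_0=C_2^2$. For $k\ge k_0$ we can write
$$
k=mk_1+m',\qquad0\le m'<k_1\le m.
$$
Choose a set $\mathcal S^*\subset\mathcal S(c^*,d_{t'};g)$ with $m'$ elements. Define
$$
\mathbf v_c=(mD\xi_{c,j}Z^j)_{j\le K}\quad(c\ne c^*),\qquad
\mathbf v_{c^*}=(mD\xi_{c^*,j}Z^j)_{j\le K}-\mathbf P(\mathcal S^*).
$$
Both $\mathbf v_c$ and $mDn_c\mathbf x_c$ vanish modulo $q$. By (11),
$$
|v_{c,j}-mDn_cx_{c,j}|\le(mD+m')C_1Z^j\le mDn_cZ^j.
$$
Lemma 4, with $n=mDn_c\le k$, gives a set $\mathcal S_c\subset\mathcal S(c,d_t;g)$ of $mDn_ch$ elements with $\mathbf P(\mathcal S_c)=\mathbf v_c$. Choose these sets one at a time, avoiding the at most $k$ values of $b$ for which $gbM_c(w)+a$ is a prime already obtained from $\mathcal S^*$ or from an earlier cell.

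Adjoin $\mathcal S^*$ to $\mathcal S_{c^*}$. The pairs $(b,M_c)$ with $b\in\mathcal S_c$ now number $mk_1+m'=k$, and
$$
\sum_{b\in\mathcal S_c}b^j=mD\xi_{c,j}Z^j\qquad(c\in\mathcal F,\ 1\le j\le K).\tag{12}
$$
Condition (i) holds by construction, (ii) follows from (7), and (iii) follows from (12) with $j=1$. Finally, (12) gives
$$
\sum_{c\in\mathcal F}\sum_{b\in\mathcal S_c}\gamma_{M_c}(b/Z)=mD\sum_{c\in\mathcal F}\Lambda_{M_c}(\boldsymbol\xi_c)=0\quad\text{in }V,
$$
which is (iv). ∎

Now let $k\ge k_0$, let $x$ be large, and take
$$
X=\bigl\lfloor x^{1/k}\exp\bigl(-\tfrac12(\log x)^{1/4}\bigr)\bigr\rfloor.
$$
By Lemmas 1 and 9, at least $2\delta X$ values of $g$ yield a product $n$ of $k$ distinct primes with $p-a\mid n-a^k$ for all $p\mid n$. Each of these primes is at most $Xe^{O(y)}$. Since $y\le(\log x)^{1/5}$, we have $n\le x$.

The least prime factor of $n$, together with its pair $(b,M)$, determines $g$. So each $n$ arises from $O(Z)$ values of $g$, and we obtain $\gg X/Z$ distinct integers $n$. As $Z\le(\log x)^{O(1)}$, this proves Theorem 2. Theorem 1 and Corollary 3 follow by Korselt's criterion for $a=1$, and by the definition of Lucas–Carmichael numbers for $a=-1$.
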